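\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition} \newtheorem{defn}{Definition}[section]
\theoremstyle{definition} \newtheorem{notation}[defn]{Notation}
\theoremstyle{remark} \newtheorem{rem}[defn]{Remark}
\theoremstyle{plain} \newtheorem{prop}[defn]{Proposition}
\theoremstyle{plain} \newtheorem{lem}[defn]{Lemma}
\theoremstyle{plain} \newtheorem{cor}[defn]{Corollary}
\theoremstyle{plain} \newtheorem*{thm*}{Theorem}
\theoremstyle{plain} \newtheorem{thm}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{{\bm{1}}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\oH}{\overline{\mathcal{H}}}
\newcommand{\oS}{\overline{\Sigma}}
\newcommand{\hh}{\mathfrak{h}}

\begin{document}

\title{Meromorphic differentials, DR cycles and integrable hierarchies of finite type}
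\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the semisimple cohomological field theories whose double ramification hierarchy is of finite type, meaning that each Hamiltonian involves only finitely many genera. They are the direct sums of shifted Witten classes of type ADE. The same list answers the question for the meromorphic differential and twisted double ramification hierarchies, for the quantum versions of all three, and for the Dubrovin--Zhang hierarchy. If a Miura transformation is allowed, exactly one more explicit family appears. We assume no homogeneity and no second Poisson bracket. The root system is extracted from the equations themselves: its roots are the linear waves, and the addition of roots is the resonance of three waves.
\end{abstract}

\begin{quotation}
\tableofcontents{}
\end{quotation}

\section{Introduction}

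\subsection{Overview}

A cohomological field theory (CohFT) gives rise to several integrable hierarchies. The Dubrovin--Zhang (DZ) hierarchy governs its intersection numbers with psi-classes \cite{DZ01,BPS12}. The double ramification (DR) hierarchy and its quantization are built from its integrals over DR cycles \cite{Bur15,BR16b}, and the classical DR hierarchy is Miura equivalent to the DZ hierarchy \cite{BLS24}. Blot and Rossi \cite{BR24} added two more constructions, based on strata of meromorphic differentials (MD) and on twisted DR cycles. For the trivial CohFT they recovered KdV.

KdV is a partial differential equation. For most CohFTs, however, these constructions produce infinite series in the dispersion parameter, with a term of order $2g+1$ for each genus $g$. Buryak and Gubarevich \cite{BG23} call a hierarchy \emph{of finite type} if these series terminate, and they ask which theories have a DR hierarchy of finite type. The only CohFTs that they list with this property come from the simple singularities. Their hierarchies are those of Drinfeld and Sokolov, by the generalized Witten conjecture \cite{GM05,FJR13,LRZ15}.

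We answer this question for all semisimple CohFTs, and we obtain a converse to the generalized Witten conjecture. For each of the four constructions, the hierarchy is of finite type if and only if the CohFT is a direct sum of ADE theories. We also classify the semisimple CohFTs whose hierarchy becomes of finite type after a Miura transformation. This list is longer, and it contains theories for which both the DR and the DZ equations are infinite series.

The closest earlier classification is Hertling's proof of Dubrovin's conjecture on polynomial Frobenius manifolds \cite{Her02}. It concerns genus $0$, it needs an Euler field, and all finite Coxeter groups occur in it. A general semisimple CohFT has no Euler field and depends on infinitely many parameters, so there is no monodromy group to start from. We construct one from the linear, quadratic and cubic terms of the equations.

Two ideas in the proof are borrowed. The first is that resonances between linear waves constrain an integrable equation. It goes back to Zakharov and Schulman \cite{ZS80}, and it underlies the symbolic method used to classify equations with one or two components \cite{SW98,MNW26}. The second is Givental's description of the action of an $R$-matrix on vertex operators and their phase factors \cite{Giv03}, see also \cite{Mil15}. We use it in the form of a formula for solitons.

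Our results do not cover non-semisimple theories, nor the partial CohFTs and F-CohFTs that are also considered in \cite{BG23}.

\subsection{Plan of the paper}

Section~\ref{sec:setting} recalls the hierarchies and the ADE theories. Section~\ref{sec:results} states the three classification theorems and some consequences.

Section~\ref{sec:solitons} gives formulas for solitons and reciprocal transformations, valid for any semisimple CohFT.

The remaining sections contain the proofs. The root system is constructed in Section~\ref{sec:roots}. The classification up to Miura transformations follows in Section~\ref{sec:miura}, and the main theorem in Section~\ref{sec:main}.

\section{Hierarchies of finite type}\label{sec:setting}

\begin{notation}
We fix a CohFT with unit $c_{g,n}:V^{\otimes n}\to H^{\rm even}(\oM_{g,n},\CC)$ of rank $N$, with metric $(\cdot,\cdot)$ and unit $\one$. We assume that it is semisimple. Thus $V$ has an orthonormal basis $e_1,\dots,e_N$ with $e_i\cdot e_j=\delta_{ij}\rho_i^{-1}e_i$ and $\one=\sum_i\rho_ie_i$. We write $t=\sum t^\alpha_de_\alpha z^d$ for the times and $\partial_a$ for the derivative along $a\in V[z]$.
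\end{notation}

\subsection{Differential polynomials}

Let $\mathcal{A}=\CC[[u^*]][u^*_{>0}][[\epsilon]]$, graded by $\deg u^\alpha_s=s$ and $\deg\epsilon=-1$. A \emph{hierarchy} is a family of commuting flows
\[
\partial_au=K_a,\qquad K_a\in V\otimes\mathcal{A}^{[1]},
\]
linear in $a\in V[z]$ and such that $\partial_\one=\partial_x$. We denote by $K_a^{(n)}$ the sum of the monomials of $K_a$ having exactly $n$ factors $u^*_*$. A \emph{Miura transformation} is an invertible change of dependent variables given by elements of $\mathcal{A}^{[0]}$ without constant term.

\begin{defn}
A hierarchy is \emph{of finite type} if every $K_a$ is a polynomial in $\epsilon$.
\end{defn}

\subsection{The hierarchies of a CohFT}

The coefficients of the Hamiltonian $\overline{H}_{\alpha,d}$ of the quantum DR, twisted DR and MD hierarchies are the integrals
\begin{equation}\label{eq:integrals}
\int_{\mathcal{Z}_g}\lambda_j\psi_0^d\,c_{g,n+1}(e_\alpha\otimes e_{\alpha_1}\otimes\cdots\otimes e_{\alpha_n}),\qquad 0\leq j\leq g,
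\end{equation}
where $\mathcal{Z}_g$ is, respectively,
\[
\DR_g(0,a_1,\dots,a_n),\qquad \DR^1_g(-1,m_1,\dots,m_n),\qquad \oH_g(-1,m_1,\dots,m_n).
\]
Here $\sum a_i=0$ and $\sum m_i=2g-1$. The three cycles have codimension $g$, and we refer to \cite{BR24} for their definitions. The classical hierarchies keep only $j=g$. We call any of these hierarchies \emph{of finite type} if each Hamiltonian involves finitely many genera. For the classical DR hierarchy this agrees with the definition above.

Let $F=\sum_g\epsilon^{2g}F_g(t)$ be the potential of $c$, and define $w$ by $(w,v)=\partial_\one\partial_vF$ for $v\in V$. No nonzero differential polynomial vanishes on $w$. By \cite{BPS12} there are $\Omega_{a,b}\in\mathcal{A}^{[0]}$, without constant term, such that
\begin{equation}\label{eq:Omega}
\partial_a\partial_bF=\Omega_{a,b}(w).
\end{equation}
The DZ hierarchy is $\partial_a(w,v)=\partial_x\Omega_{a,v}$. It is Miura equivalent to the classical DR hierarchy \cite{BLS24}.

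\subsection{$R$-matrices}

An \emph{$R$-matrix} is a series $R\in{\rm Id}+z\,{\rm End}(V)[[z]]$ with $R(z)R(-z)^T={\rm Id}$. We denote by $R.c$ the sum over stable graphs with $R(\psi)$ on the legs, with $\psi(\one-R(\psi)\one)$ on the forgotten legs, and with
\[
E_R(z,z')=\frac{{\rm Id}-R(z)R(z')^T}{z+z'}
\]
on the edges. Our $R$ is the inverse of the one in \cite{PPZ15}, so that $P.(R.c)=(RP).c$. We view $E_R$ as a symmetric tensor in $V[[z]]\widehat\otimes V[[z']]$. By Teleman's theorem \cite{Tel12}, we have $c=R.c^{\rm top}$ for some $R$, where $c^{\rm top}$ is the degree $0$ part of $c$.

\subsection{ADE theories}\label{subsec:ADE}

Let $\Phi\subset\hh$ be an irreducible root system of type A, D or E, with Weyl group $W$ and Coxeter number $h$. Let $f_1,\dots,f_n$ be basic invariants, $f_n$ being the only one of degree $h$. The quotient $\hh/W$ is the base of the versal deformation of the simple singularity of type $\Phi$. It is a Frobenius manifold whose unit is a constant multiple of $\partial/\partial f_n$ \cite{Dub96}. A point $\tau$ is semisimple when the deformed function is Morse. Equivalently, over each point of the line $\tau+\CC\one$, the positive roots that vanish are pairwise orthogonal.

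Witten's class of type $\Phi$ is a CohFT with this Frobenius manifold \cite{FJR13,LRZ15}. Put $\delta=1-2/h$. Its phase space is graded, with degrees in $[0,\delta]$ and $\deg\one=0$. On homogeneous vectors $v_i$ the class has complex degree
\begin{equation}\label{eq:degree}
\delta(g-1)+\sum_i\deg v_i.
\end{equation}

\begin{defn}
An \emph{irreducible ADE theory} is Witten's class shifted to a semisimple point $\tau\in\hh/W$ and multiplied in genus $g$ by $\kappa^{1-g}$, for some $\kappa\in\CC^*$. Its metric is multiplied by $\kappa$. An \emph{ADE theory} is a direct sum of irreducible ones. We denote the units of the summands by $\one_\mu$ and their ranks by $N_\mu$.
\end{defn}

The DZ hierarchy of an irreducible ADE theory is the Drinfeld--Sokolov hierarchy of type $\Phi$ in normal coordinates \cite[Theorem A.3]{LRZ15}. In particular, all its $\Omega_{a,b}$ are polynomials in $\epsilon$. Changing $\tau$ amounts to a translation of $w$ and a triangular linear change of times.

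\section{The classification}\label{sec:results}

\subsection{Main theorem}

\begin{thm}[Main theorem]\label{thm:main}
Let $c$ be a semisimple CohFT with unit. The following are equivalent.
\begin{enumerate}
\item $c$ is an ADE theory.
\item There is $g_0$ such that $\int_{\DR_g(a_1,\dots,a_n)}\lambda_g\,c_{g,n}=0$ for all $g\geq g_0$, all $n$ and all $a_1,\dots,a_n$.
\item The DR hierarchy of $c$ is of finite type.
\item The twisted DR hierarchy of $c$ is of finite type.
\item The MD hierarchy of $c$ is of finite type.
\item The DZ hierarchy of $c$ is of finite type.
\end{enumerate}
In each of the items $3$, $4$ and $5$ one may take either the classical or the quantum hierarchy.
\end{thm}

We prove this theorem in Section~\ref{sec:main}.

\subsection{Finite type up to Miura transformations}

Miura transformations do not preserve finite type. The invariant statement is the following.

\begin{thm}\label{thm:miura}
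The DR hierarchy of a semisimple CohFT $c$ is Miura equivalent to a hierarchy of finite type if and only if $c=({\rm Id}-zE).c^\circ$, where $c^\circ$ is an ADE theory and
\[
E=\sum_{\mu,\nu}E_{\mu\nu}\,\one_\mu\otimes\one_\nu
\]
is a symmetric tensor which satisfies $E^2=0$ and $E\one=0$ as an endomorphism of $V$.
\end{thm}

\begin{rem}
If no summand has type $A_1$, then all $\one_\mu$ are isotropic and any symmetric matrix $(E_{\mu\nu})$ is allowed. For a single summand, ${\rm Id}-zE$ is the type of $R$-matrix that produces Dubrovin's inversion symmetry \cite{DSS13}. That symmetry acts on the principal hierarchy by a reciprocal transformation \cite{LXZ12}.
\end{rem}

Both theorems rest on a third one, whose hypothesis only involves terms up to cubic order.

\begin{thm}\label{thm:cubic}
For a semisimple CohFT $c$, the following are equivalent.
\begin{enumerate}
\item After a Miura transformation of the DR hierarchy, $K_a^{(1)}$, $K_a^{(2)}$ and $K_a^{(3)}$ are polynomials in $\epsilon$ for all $a$.
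\item After a Miura transformation of the DR hierarchy, $K_a^{(n)}$ is a polynomial in $\epsilon$ for all $a$ and $n$.
\item $c=P.c^\circ$, where $c^\circ$ is an ADE theory and $P$ is a polynomial $R$-matrix with $P(z)\one=\one$.
\end{enumerate}
\end{thm}

\subsection{Consequences}

\begin{cor}
\begin{enumerate}
\item A semisimple CohFT whose DR hierarchy is of finite type is a direct sum of homogeneous CohFTs.
\item In rank $1$, the DR hierarchy is Miura equivalent to one of finite type only for the trivial CohFT and its rescalings.
\item If $E\neq0$ in Theorem~\ref{thm:miura}, then the hierarchy is of finite type in suitable coordinates, but neither in the DR nor in the DZ coordinates.
\end{enumerate}
\end{cor}

\begin{proof}
The first item is contained in Theorem~\ref{thm:main}. The second follows from Theorem~\ref{thm:miura}, since $E\one=0$ forces $E=0$ in rank $1$. The third is proved in Sections~\ref{subsec:DZ} and~\ref{subsec:DR}.
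\end{proof}

\section{Solitons and reciprocal transformations}\label{sec:solitons}

\subsection{Frequencies and phase factors}

Write $c=R.c^{\rm top}$. Let $\widehat\Sigma$ be the disjoint union of $N$ formal discs, with centres $o_1,\dots,o_N$. On each disc we have a coordinate $s$, and we set
\[
\sigma(s)=-s,\qquad\theta=s\,ds,\qquad\partial=s^{-1}\partial_s .
\]
Let $\chi_d=2s^{2d+1}/(2d+1)!!$ for $d\geq0$, and extend this to $d\in\mathbb{Z}$ by $\partial\chi_d=\chi_{d-1}$. For a point $p$ with coordinate $s$ on the $i$-th disc, define the linear form $\ell_p(vz^d)=(v,e_i)\chi_d(s)$. The \emph{frequencies} and the \emph{wave number} are
\[
\omega_a(p)=\ell_p(Ra),\quad a\in V[z,z^{-1}],\qquad\qquad k=\omega_\one=2\rho_is+O(s^3).
\]
They are odd under $\sigma$ and satisfy
\begin{equation}\label{eq:ladder}
d\omega_{za}=\omega_a\,\theta .
\end{equation}
The same definition makes sense for $a\in V[[z]]$, and $a\mapsto\omega_a$ is injective. Define $V$-valued series $y_m$ by $(y_m,v)=\omega_{vz^{m-1}}$. Then $\partial y_m=y_{m-1}$, and $y_m=\chi_{m-1}(s)\,(e_i+O(s^2))$ on the $i$-th disc.

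For points $p$, $q$ with coordinates $s$, $s'$ on the $i$-th and $j$-th discs, put
\begin{equation}\label{eq:A}
A(p,q)=\left(\frac{s-s'}{s+s'}\right)^{2\delta_{ij}}\exp E_R(\ell_p,\ell_q),\qquad B(p,q)=\partial_q\log A(p,q).
\end{equation}
The function $A$ is symmetric and $A(p,\sigma q)=A(p,q)^{-1}$. Hence $B$ is odd in $q$.

Let $X=\partial_p+\partial_q$. We have $X\log\left(\frac{s-s'}{s+s'}\right)^2=-\chi_{-1}(s)\chi_{-1}(s')$. The definition of $E_R$ gives $XE_R(\ell_p,\ell_q)=\delta_{ij}\chi_{-1}(s)\chi_{-1}(s')-(y_0(p),y_0(q))$. Therefore
\begin{equation}\label{eq:X}
B(p,q)+B(q,p)=-(y_0(p),y_0(q)),\qquad XB=-(y_0(p),y_{-1}(q)).
\end{equation}

For an ADE theory the $y_m$ are the periods of the vanishing cycles. We need the following known description of them.

\begin{thm*}[\cite{Giv03,GM05,Loo75}]
Consider an irreducible ADE theory at $\tau$. Let $\xi(\lambda)\in\hh$ be the multivalued lift of $\lambda\mapsto\tau-\lambda\one$. Let $\Sigma_\tau\to\CC$ be the associated branched cover whose sheets are the roots $p\in\Phi$. The zeros $o_i$ of the function $(p,\xi)$ on $\Sigma_\tau$ lie over the canonical coordinates $u_i$, one for each $i$. Put $\lambda=u_i+s^2/2$ near $o_i$.

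Then the $\omega_a$, for $a\in V[z]$, are the expansions of regular functions on $\Sigma_\tau$ that are linear in the root. They satisfy $\omega_{vz^d}=o(\lambda^{d+1})$ at infinity, and $k=\varkappa\,(p,\xi)$ for a constant $\varkappa\neq0$.
\end{thm*}

Rescaling by $\kappa$ multiplies $\varkappa$ by $\sqrt\kappa$, so every nonzero value of $\varkappa$ occurs.

\subsection{Solitons}

Let $p_1,p_2,p_3\in\widehat\Sigma$ have coordinates $s_1,s_2,s_3$, and let $\zeta_1,\zeta_2,\zeta_3$ be commuting variables with $\zeta_j^2=0$. For $I\subset\{1,2,3\}$ we write $\zeta_I=\prod_{j\in I}\zeta_j$, $\omega_{I,a}=\sum_{j\in I}\omega_a(p_j)$ and $k_I=\omega_{I,\one}$. A differential polynomial of fixed degree can be evaluated at $\epsilon=1$ on combinations of the $\zeta_Ie^{\omega_{I,t}}$, because each $x$-derivative raises the order in $s_1,s_2,s_3$.

\begin{prop}\label{prop:soliton}
Let
\[
Z=\sum_{I\subset\{1,2,3\}}\zeta_I\,e^{\omega_{I,t}}\prod_{j,l\in I,\ j<l}A(p_j,p_l).
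\]
Then $(w,v)=\partial_\one\partial_v\log Z$ defines a solution of the DZ hierarchy at $\epsilon=1$.
\end{prop}

\begin{proof}
Replace $s_j$ by $\epsilon s_j$ and $t$ by $t/\epsilon$, and put $\widetilde F=\epsilon^2\log Z$. This is a power series in $t$ and $\epsilon$ with nilpotent coefficients. We show that it satisfies \eqref{eq:Omega}. Each coefficient of that identity involves finitely many coefficients of $r=\log R$, so we may assume that $r$ is a polynomial.

Let $F^\varsigma$ and $\widetilde F^\varsigma$ be the two functions attached to the $R$-matrix $e^{\varsigma r}$. In the second one, multiply $\zeta_j$ by $\exp\frac12E_{e^{\varsigma r}}(\ell_{p_j},\ell_{p_j})$. Up to an additive constant, both satisfy
\[
\partial_\varsigma F=\partial_{r\mathbf{q}}F+\frac12\sum r^{ab}\left(\epsilon^2\partial_a\partial_bF+\partial_aF\,\partial_bF\right),\qquad \sum r^{ab}\,a\otimes b=-\frac{r(z)+r(z')^T}{z+z'} .
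\]
For $F^\varsigma$ we take $\mathbf{q}=t-z\one$, and this is Givental's infinitesimal formula. For $\widetilde F^\varsigma$ we take $\mathbf{q}=t$. The equation is linear in $e^{F/\epsilon^2}$, and each term of $Z$ satisfies it.

Let $\mathcal{D}=\partial_\varsigma-\partial_{r\mathbf{q}}-\sum r^{ab}(\partial_aF)\partial_b$. Differentiating the equation shows that $\mathcal{D}$ sends each $t$-derivative of $F$ of order at least $2$ to a polynomial in such derivatives. This polynomial is the same for $F^\varsigma$ and $\widetilde F^\varsigma$.

Let $\mathcal{E}=\partial_a\partial_bF-\Omega^\varsigma_{a,b}(w)$. Then $\mathcal{D}^m\mathcal{E}|_{\varsigma=0}$ is a universal expression in derivatives of order at least $2$, and it vanishes on $F^0$. Now $F^0$ is a sum of $N$ rescaled Witten--Kontsevich potentials, and $e^{\widetilde F^0/\epsilon^2}$ is a product of Hirota's soliton tau functions of KdV. For both, these derivatives are given by the same differential polynomials in the $N$ KdV fields. After this substitution, $\mathcal{D}^m\mathcal{E}|_{\varsigma=0}$ is a differential polynomial vanishing on the Witten--Kontsevich solutions. So it is zero, and it vanishes on $\widetilde F^0$ as well.

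Since $\mathcal{D}-\partial_\varsigma$ only involves $t$-derivatives, induction on $m$ shows that all $\varsigma$-derivatives of $\mathcal{E}(\widetilde F^\varsigma)$ vanish at $\varsigma=0$. Its coefficients are polynomials in $\varsigma$, so it vanishes at $\varsigma=1$.
\end{proof}

The function $B$ can be read from this solution in any system of coordinates.

\begin{cor}\label{cor:residue}
Every hierarchy Miura equivalent to the DZ hierarchy has a solution
\[
u=\sum_{I\neq\emptyset}\zeta_I\,e^{\omega_{I,t}}\phi_I,\qquad\phi_I\in V\otimes{\rm Frac}\,\CC[[s_j:j\in I]],\qquad\phi_j=\phi(p_j)\neq0,
\]
with the following property. Along $p_3=\sigma p_2$, the coefficient $\phi_{23}$ is regular, $\phi_{123}$ has at most a simple pole, and
\begin{equation}\label{eq:residue}
(k_{23}\,\phi_{123})\big|_{p_3=\sigma p_2}=f(p_2)\,B(p_1,p_2)\,\phi(p_1),
\end{equation}
where $f$ is a nonzero Laurent series on each disc.
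\end{cor}

\begin{proof}
Write $A_{jl}=A(p_j,p_l)$. For the DZ hierarchy we have $(\phi_I,v)=k_I\,\omega_{I,v}\,C_I$, where
\[
C_j=1,\qquad C_{jl}=A_{jl}-1,\qquad C_{123}=A_{23}(A_{12}A_{13}-1)-A_{12}-A_{13}+2 .
\]
Along $s_2+s_3=0$, the factor $A_{23}$ has a double pole and $k_{23}\,\omega_{23,v}$ vanishes to order $2$. Moreover,
\[
A_{12}A_{13}-1=(s_2+s_3)\,s_2B(p_1,p_2)+O\left((s_2+s_3)^2\right).
\]
This gives the claim for the DZ hierarchy.

A Miura transformation with linear part $M(\partial_x)$ replaces $\phi_I$ by $M(k_I)\phi_I$ plus products of the $\phi_J$, $J\subsetneq I$, with power series coefficients. These products are regular along $p_3=\sigma p_2$, where $k_{123}=k_1$. So the property is preserved.
\end{proof}

\subsection{Reciprocal transformations}

Let $c^\circ$ be a semisimple CohFT and let $P$ be a polynomial $R$-matrix with $P\one=\one$. We mark the objects attached to $c^\circ$ with a circle. The tensor $E_P$ is finite. We regard it as a map $V[z]^*\to V[z]$, and we regard $\Omega^\circ=(\Omega^\circ_{a,b})$ as a map in the opposite direction with coefficients in $\mathcal{A}$. We extend $b\mapsto\partial^\circ_b$ linearly over $\mathcal{A}$.

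\begin{lem}\label{lem:reciprocal}
The DZ hierarchy of $P.c^\circ$ is Miura equivalent to the hierarchy with dependent variable $w^\circ$ and flows
\begin{equation}\label{eq:reciprocal}
\partial_a=\partial^\circ_{SPa},\qquad S=({\rm Id}-E_P\Omega^\circ)^{-1},
\end{equation}
written in terms of the new space derivative $\partial_x=\partial^\circ_{S\one}$.
\end{lem}

\begin{proof}
The potential $F$ of $P.c^\circ$ is a sum over connected graphs, with derivatives of $F^\circ$ at $Pt$ on the vertices, $E_P$ on the edges and a factor $\epsilon^2$ for each loop. Let $\tilde t$ be the formal solution of $\tilde t=Pt+E_P\,dF^\circ(\tilde t)$. Then $\partial_a\tilde t=SPa$, so $w^\circ(\tilde t)$ evolves by \eqref{eq:reciprocal}.

Modulo $\epsilon$ and lower derivatives, $\partial_x^nw^\circ$ is $(\partial_x^\circ)^nw^\circ$ multiplied by a matrix ${\rm Id}+O(w^\circ)$. Hence the two families of jet variables generate the same graded algebra $\mathcal{A}$, and \eqref{eq:reciprocal} is an evolutionary system with respect to $\partial_x$.

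The trees contribute $(\partial_{Pa}F^\circ)(\tilde t)$ to $\partial_aF$. Any other graph is a graph without univalent vertices, with trees attached to it. Summing over the attached trees moves the point of evaluation from $Pt$ to $\tilde t$. So these graphs contribute to $F$ a differential polynomial of degree $-2$ in $w^\circ(\tilde t)$.

It follows that $(w,v)=\partial_\one\partial_vF$ is a differential polynomial of degree $0$ in $w^\circ(\tilde t)$. Modulo $\epsilon$ and quadratic terms it equals $(w^\circ,v)$, so it defines a Miura transformation. This transformation identifies the two systems, because it does so on the solution $w$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cubic}}\label{sec:roots}

\subsection{Strategy of the proof}

Item $3$ implies item $2$ by Lemma~\ref{lem:reciprocal}. Indeed, the $\Omega^\circ_{a,b}$ are polynomials in $\epsilon$ without constant term, and $\partial_x-\partial_x^\circ$ increases the number of factors in a monomial. So only finitely many terms contribute to each $K_a^{(n)}$. Item $2$ clearly implies item $1$.

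From now on we fix a hierarchy as in item $1$ and set $\epsilon=1$. We proceed in four steps.
\begin{enumerate}
\item The linear terms show that the frequencies live on an algebraic curve.
\item The quadratic and cubic terms show that $B$ is rational and that its poles come from resonances.
\item The residues of $B$ define root systems, and the curve is a cover of a union of lines whose sheets are the roots.
\item The degree of $k$ identifies this cover with a union of curves $\Sigma_\tau$.
\end{enumerate}

\subsection{The spectral curve}

\begin{lem}\label{lem:curve}
There is a smooth projective curve $\oS$, possibly disconnected, with a function $k$ of degree $N$ having simple zeros $o_1,\dots,o_N$, such that $\widehat\Sigma$ is the formal neighbourhood of these zeros. The frequencies, the form $\theta$ and the involution $\sigma$ extend to $\oS$. The $\omega_a$, for $a\in V[z]$, generate the $\CC(k)$-algebra of rational functions. They and $\theta$ are regular on $\Sigma=\{k\neq\infty\}$.
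\end{lem}

\begin{proof}
Write $K_a^{(1)}=L_a(\partial_x)u$, where $L_a$ is a polynomial matrix. On each disc $k$ is a coordinate, and $L_a(k)\phi=\omega_a\phi$. The $N$ joint eigenvalues so obtained are distinct, since $\omega_v=k(v,e_i)/\rho_i+O(k^3)$ on the $i$-th disc. Hence the $\CC(k)$-algebra generated by the $L_a$ becomes $\CC((k))^N$ after extension of scalars. It is the algebra of rational functions on the required curve.

The $\omega_a$ are integral over $\CC[k]$, so they are regular on $\Sigma$. The involution $\sigma$ preserves the algebra because the generators are odd. Finally, $\theta=d\omega_{z\one}/k$ is regular on $\Sigma$ away from the $o_i$, and it equals $s\,ds$ at the $o_i$.
\end{proof}

Every component of $\oS$ contains some $o_i$. So identities between rational functions can be checked on $\widehat\Sigma$, and \eqref{eq:ladder} holds on $\oS$.

We call an irreducible curve $C\subset\oS\times\oS$ \emph{parallel} if it is not a fibre of either projection and $\theta(p)=\theta(q)$ on $C$. We call it \emph{trivial} if $q=p$ or $q=\sigma p$ on it.

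\begin{lem}\label{lem:trivial}
Let $C$ be parallel. Suppose that there is a function $\varphi$ on $C$ with $\omega_a(p)=\varphi\,\omega_a(q)$ for all $a\in V[z]$. Then $C$ is trivial.
\end{lem}

\begin{proof}
Differentiating the relation for $za$ gives $d\varphi=0$, so $\varphi$ is a nonzero constant. The curve $C$ passes through a point $(p_0,o_j)$. There $k(p_0)=0$, so $p_0=o_i$ for some $i$. On a branch of $C$ through this point we have $s^2=s'^2$. The leading terms of the $\omega_v$ then give $i=j$.
\end{proof}

\subsection{Resonances}

\begin{prop}\label{prop:poles}
The series $B$ are the expansions of a single rational function on $\oS\times\oS$. Let $C$ be a polar curve of $B$ which is not a fibre. Then $C$ is parallel and the pole is simple. If $C$ is not trivial, there are a sign and a nonconstant rational map $r:C\to\oS$ such that $\theta(r)=\theta(p)$ and
\begin{equation}\label{eq:resonance}
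\omega_a(r)=\omega_a(p)\pm\omega_a(q)\qquad\text{for all }a\in V[z].
\end{equation}
\end{prop}

\begin{proof}
\emph{Rationality.} The solution of Corollary~\ref{cor:residue} satisfies
\begin{equation}\label{eq:recursion}
\left(\omega_{I,a}-L_a(k_I)\right)\phi_I=\Gamma_{I,a}.
\end{equation}
Here $\Gamma_{I,a}$ is a sum over the partitions of $I$ into at least two parts $J$. Each term is multilinear in the $\phi_J$ and, by our hypothesis, polynomial in the $k_j$.

For $|I|\geq2$ the matrices on the left have no common kernel. Otherwise, on some disc the function $\omega_a(k)$ would satisfy $\omega_a(k_I)=\omega_{I,a}$ for all $a$. It would then be linear in $k$, whereas $\omega_{z\one}$ has order $3$. So the $\phi_I$ are determined by $\phi$.

We rescale each $\zeta_j$ by a Laurent series in $s_j$, so that the eigenvector $\phi$ becomes rational on $\oS$. In \eqref{eq:residue} this only changes $f$. By \eqref{eq:recursion}, all $\phi_I$ are now rational, and hence so is $\Psi(p,q)=f(q)B(p,q)$. By \eqref{eq:A}, the residue of $\Psi(p,q)\theta(p)$ at $p=q$ is $-2f(q)$. Thus $f$ and $B$ are rational.

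\emph{Poles.} By \eqref{eq:X}, the function $XB$ has poles only along fibres. So $X$ is tangent to $C$, that is, $C$ is parallel. Along the trivial curves the poles are simple by \eqref{eq:A}. Assume now that $C$ is not trivial, and put $\dot\omega_a=d\omega_a/dk=\omega_{a/z}/\omega_{\one/z}$. By Lemma~\ref{lem:trivial} there is $b\in V[z]$ such that
\begin{equation}\label{eq:velocity}
\dot\omega_b(p)-\dot\omega_b(q)\not\equiv0\quad\text{on }C.
\end{equation}

Let $\phi^*$ be the rational left eigenvector of the $L_a$ with $\langle\phi^*,\phi\rangle=1$. Take $p_1=p$ and $p_2=q$, and let $p'$ be the point near $p$ with $k(p')=k_{123}$. Pair \eqref{eq:recursion} for $I=\{1,2,3\}$ with $\phi^*(p')$ and let $p_3$ tend to $\sigma q$. Since $\omega_{123,b}-\omega_b(p')=k_{23}(\dot\omega_b(q)-\dot\omega_b(p))+O(k_{23}^2)$, we get
\[
\left(\dot\omega_b(q)-\dot\omega_b(p)\right)\Psi(p,q)=\left\langle\phi^*(p),\Gamma_{123,b}(p,q,\sigma q)\right\rangle .
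\]
The right-hand side is an affine function of $\phi_{12}(p,q)$ and $\phi_{12}(p,\sigma q)$, whose coefficients have poles only along fibres. The curve $({\rm id}\times\sigma)C$ is also parallel and not trivial. So it suffices to prove the following: if $\phi_{12}$ has a pole along a nontrivial parallel curve $C$, then the pole is simple and \eqref{eq:resonance} holds with the plus sign.

By \eqref{eq:recursion}, the leading coefficient of $\phi_{12}$ along $C$ is a joint eigenvector of the $L_a(k_{12})$, with eigenvalues $\omega_a(p)+\omega_a(q)$. If $k_{12}$ were constant on $C$, these eigenvalues would be constant too. Differentiating them would give $\omega_a(p)=-\omega_a(q)$, which contradicts Lemma~\ref{lem:trivial}.

So $k_{12}$ is not constant on $C$. Near a general point of $C$, the $L_a(k_{12})$ are then diagonal in a holomorphic basis $\phi(r_1),\dots,\phi(r_N)$, where $k(r_l)=k_{12}$. The $l$-th component of $\phi_{12}$ becomes holomorphic after multiplication by any of the functions
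\[
\omega_a(p)+\omega_a(q)-\omega_a(r_l).
\]
If this component has a pole, all these functions vanish on $C$. This is \eqref{eq:resonance} with $r=r_l$. For $a=b$, the derivative of this function along $\partial/\partial k_1-\partial/\partial k_2$ is \eqref{eq:velocity}. So the pole is simple.

The map $r$ is rational because the $\omega_a$ generate the functions on $\oS$. Differentiating \eqref{eq:resonance} gives $\theta(r)=\theta(p)$.
\end{proof}

We also need the expansion of $B$ at $q=o_j$, for a general point $p\in\oS$. It is
\begin{equation}\label{eq:expansion}
B(p,q)=-\sum_{m\geq0}(-1)^m\left(y_{-m}(p),y_m(q)\right).
\end{equation}
Indeed, the difference of the two sides is an odd Laurent series in $s'$, and it is killed by $X$ by \eqref{eq:X}. If it were nonzero, its lowest term would survive in its image under $X=\partial_p+s'^{-1}\partial_{s'}$.

\subsection{The root system}

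Let $\mathbb{K}$ be the field of convergent Puiseux series in a variable $\lambda$. A \emph{wave} is a point $p\in\oS(\mathbb{K})$ with $p^*\theta=d\lambda$. Its \emph{centre} is its value at $\lambda=0$. A wave is determined by the linear map $a\mapsto\omega_a(p)$, and we identify it with this vector of ${\rm Hom}_\CC(V[z],\mathbb{K})$. In particular $\sigma p=-p$.

The rational form $d\log A=B(q,p)\theta(p)+B(p,q)\theta(q)$ is closed and symmetric. So it has a constant residue along each polar curve. For two waves $p$ and $q$, let $G(p,q)$ be the residue of $B(p,\cdot)\theta$ at $q$. It is the residue of $d\log A$ along the polar curve containing $(p,q)$, and it is zero if there is no such curve. Thus $G$ is symmetric, takes values in $\CC$, and $G(p,p)=2$. We join two waves by an edge when $G(p,q)\neq0$.

\begin{prop}\label{prop:roots}
Each connected component $\Phi$ of this graph is an irreducible root system of type A, D or E, with bilinear form $G$.
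\end{prop}

\begin{proof}
Suppose that $\sum c_jp_j=0$ with $c_j\in\CC$. Differentiating gives $\sum c_jy_{-m}(p_j)=0$ for all $m\geq0$. Hence $\sum c_jB(p_j,\cdot)=0$ by \eqref{eq:expansion}. So $G$ extends to a symmetric bilinear form on the span of the waves.

Let $G(p,q)\neq0$ and $q\neq\pm p$. By Proposition~\ref{prop:poles}, one of the vectors $r=p\pm q$ is a wave. From $2=G(r,r)=4\pm2G(p,q)$ we obtain
\[
G(p,q)=\mp1,\qquad r=p-G(p,q)\,q .
\]
So $G$ is integral, and $\Phi$ is stable under the reflections $s_q:p\mapsto p-G(p,q)q$.

Any two elements of $\Phi$ are at distance at most $2$. Indeed, if $p,q,q',p'$ were a shortest path, then $s_{q'}q$ would be adjacent to both $p$ and $p'$. Each wave has finitely many neighbours, so $\Phi$ is finite.

The reflections therefore generate a finite group, which preserves a Euclidean product on the real span of $\Phi$. For this product, the $G(p,q)$ are the Cartan numbers. They are symmetric and $\Phi$ is connected, so all roots have the same length.
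\end{proof}

Call two general points of $\oS$ equivalent if they are the centres of waves in the same component $\Phi$. As distances are at most $2$, this is an algebraic equivalence relation with finite classes. Let $\pi:\oS\to Y$ be the quotient. Here $Y$ is the normalization of the image of the map that sends a point to its class in a symmetric power of $\oS$.

The polar curves are parallel, so $\theta=\pi^*\theta_Y$ for a rational form $\theta_Y$. Over each component of $Y$, the sheets of $\pi$ form a root system $\Phi$, and the $\omega_a$ are linear in the root. We denote by $\hh$ the complex span of $\Phi$ and by $W$ its Weyl group.

\subsection{Monodromy}

\begin{lem}\label{lem:local}
Let $b\in Y$ be a point which is not a pole of $\theta_Y$, and let $J=\{j:\pi(o_j)=b\}$. Then $\theta_Y(b)\neq0$, and $k$ is finite on $\pi^{-1}(b)$. For each $j\in J$, exactly two roots $\pm\gamma_j$ tend to $o_j$. The $\gamma_j$ are pairwise orthogonal, and the local monodromy at $b$ is $\prod_{j\in J}s_{\gamma_j}$.
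\end{lem}

\begin{proof}
Let $\lambda$ be the primitive of $\theta_Y$ that vanishes at $b$. We view the sheets near $b$ as waves.

The form $\theta$ has a simple zero at $o_j$, and $\pi\circ\sigma=\pi$. So $\pi$ has ramification index $2$ at $o_j$, and $\theta_Y$ is regular and nonzero at $\pi(o_j)$. This gives the roots $\pm\gamma_j$, which are exchanged by the monodromy. For $i\neq j$, formula \eqref{eq:A} shows that the only poles of $B$ through $(o_i,o_j)$ are fibres. Hence $G(\gamma_i,\gamma_j)=0$.

Let $\gamma\in\hh$ be orthogonal to all $\gamma_j$, $j\in J$, and define $B(\gamma,q)$ by linearity. Fix any $j\in\{1,\dots,N\}$ and consider this function near $\lambda=0$, $q=o_j$. Apart from fibres, its only possible poles are $q=\pm\gamma_j$, when $j\in J$. They are simple with residue $\pm G(\gamma,\gamma_j)=0$, so they are absent.

Therefore the coefficients of the expansion of $B(\gamma,q)$ at $q=o_j$ have poles of bounded order at $\lambda=0$. By \eqref{eq:expansion}, the coefficient of $s'^{2m-1}$ is a nonzero multiple of $(y_{-m}(\gamma),e_j)$, plus a constant linear combination of components of the $y_{-m'}(\gamma)$ with $m'<m$. So all derivatives of $y_0(\gamma)$ with respect to $\lambda$ have poles of bounded order. A Puiseux series with this property is a power series in $\lambda$. By \eqref{eq:ladder}, all $\omega_a(\gamma)$ are then power series in $\lambda$.

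If $J$ is empty, this applies to every root. The $\omega_a$ generate the functions on $\oS$, so $\lambda$ is a local coordinate at each point of $\pi^{-1}(b)$. In particular $\theta_Y(b)\neq0$. In all cases the monodromy fixes the orthogonal complement of the $\gamma_j$. The function $k$ is finite on this complement and on the $\gamma_j$, hence on all roots.
\end{proof}

\begin{lem}
Each component of $Y$ is a projective line with a coordinate $\lambda$ such that $\theta_Y=d\lambda$. The poles of $k$ are exactly the points over $\lambda=\infty$.
\end{lem}

\begin{proof}
Suppose that $\theta_Y$ has at most simple poles on a component, and let $o_i$ lie over that component. By \eqref{eq:ladder}, the pole orders of $\omega_{z^de_i}$ over the component do not increase with $d$. But this function has a zero of order $2d+1$ at $o_i$, which is impossible for large $d$.

So $\theta_Y$ has a multiple pole. It has no zeros by Lemma~\ref{lem:local}, and the first claim follows. The second follows from Lemma~\ref{lem:local} and from the regularity of $\theta$ on $\Sigma$.
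\end{proof}

\subsection{Behaviour at infinity}

Fix a component of $Y$. Number the points $o_i$ over it by $1,\dots,n$, and put $u_i=\lambda(o_i)$. Over this component, $k$ has degree $n$. Define the multivalued function $\xi(\lambda)\in\hh$ by $k(p)=G(p,\xi)$.

Choose a general base point $\lambda_*$. We transport the roots $\gamma_1,\dots,\gamma_n$ to it along straight segments.

\begin{lem}
The roots $\gamma_1,\dots,\gamma_n$ form a basis of $\hh$.
\end{lem}

\begin{proof}
Each component of $\oS$ contains some $o_i$. So each root is obtained from some $\gamma_i$ by monodromy, that is, by a product of the $s_{\gamma_j}$. Hence the $\gamma_i$ span $\hh$.

By \eqref{eq:ladder} and Laplace's method, as $d\to\infty$ we have
\[
y_{d+1}(\gamma_i)\big|_{\lambda_*}=\int_{u_i}^{\lambda_*}\frac{(\lambda_*-\lambda)^d}{d!}\,y_0(\gamma_i)\,d\lambda=\left(\pm\sqrt{2\pi}\,e_i+o(1)\right)\frac{(\lambda_*-u_i)^{d+1/2}}{\Gamma(d+3/2)} .
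\]
Suppose that $\sum c_i\gamma_i=0$ is a nontrivial relation. Among the $u_i$ with $c_i\neq0$, let $u$ be the one farthest from $\lambda_*$. Then $\sum_{u_i=u}\pm c_ie_i=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:line}
The functions $f_1(\xi),\dots,f_{n-1}(\xi)$ are constant, and $f_n(\xi)$ is a polynomial of degree $1$ in $\lambda$.
\end{prop}

\begin{proof}
The monodromy $T\in W$ at infinity is a product of $n$ reflections in linearly independent roots. So it fixes no nonzero vector of $\hh$ \cite{Car72}.

We claim that $T$ has at least $n$ orbits on $\Phi$. The argument is of the kind used by Kostant for Coxeter elements \cite{Kos59}. Lift $T$ to an inner automorphism of the simple Lie algebra of type $\Phi$. Its fixed space has dimension at least the rank $n$. The Cartan subalgebra contributes nothing to this space, and each orbit of roots contributes at most $1$. The claim follows.

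The orbits are the points over $\lambda=\infty$. Each of them is a pole of $k$, and $k$ has degree $n$. So there are exactly $n$ orbits and all poles are simple. Thus $k(p)$ grows exactly like $\lambda^{1/m(p)}$, where $m(p)$ is the size of the orbit of $p$.

Let $m$ be the least of the $m(p)$. Then $\xi=\lambda^{1/m}(\xi_0+o(1))$ with $\xi_0\neq0$, and $G(p,\xi_0)\neq0$ exactly when $m(p)=m$. The span of these roots is stable under their own reflections. It is also stable under the other reflections, since those fix $\xi_0$. So the span is $\hh$, and $T^m={\rm Id}$. All orbits therefore have size $m$. From $nm=|\Phi|=nh$ we get $m=h$.

Each $f_j(\xi)$ is single-valued and finite on $\CC$. So it is a polynomial in $\lambda$ of degree at most $(\deg f_j)/h$. For $j<n$ it is constant, which also gives $f_j(\xi_0)=0$. Since $\xi_0\neq0$, the leading coefficient $f_n(\xi_0)$ of $f_n(\xi)$ is nonzero.
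\end{proof}

\subsection{End of the proof}

By Proposition~\ref{prop:line}, there are $\varkappa\neq0$ and $\tau\in\hh/W$ such that $\xi/\varkappa$ lifts the line $\tau-\lambda\one$. The only zeros of $k$ are the $o_i$. So the roots that vanish at a point of this line are the $\pm\gamma_j$ of Lemma~\ref{lem:local}. These are pairwise orthogonal, hence $\tau$ is semisimple.

Take the irreducible ADE theory at $\tau$ with constant $\varkappa$. Let $c^\circ$ be the direct sum of these theories over the components of $Y$. Then $\Sigma$ is the union of the curves $\Sigma_\tau$, and $k=k^\circ$. In particular the numbers $\rho_i$ of the two theories agree, so we can identify their topological parts. Put $P=(R^\circ)^{-1}R$. Then
\[
c=P.c^\circ,\qquad\omega_a=\omega^\circ_{Pa}\ \text{ on }\widehat\Sigma,
\]
and $k=k^\circ$ gives $P\one=\one$.

It remains to see that $P$ is a polynomial. Let $v\in V$, and choose $M$ such that $\omega_v=o(\lambda^M)$ at infinity. Write $Pv=a+z^Mb$ with $\deg a<M$, and put $\varphi=\omega_v-\omega^\circ_a$. This function is regular on $\Sigma$ and linear in the root. It is $o(\lambda^M)$ at infinity, and its expansion on $\widehat\Sigma$ is $\omega^\circ_{z^Mb}$.

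Near a finite point, $\partial^M\varphi$ is finite on the roots $\gamma_j$, where it equals $\omega^\circ_b$. On their orthogonal complement, $\varphi$ is single-valued and bounded, so $\partial^M\varphi$ is finite there as well. Thus $\partial^M\varphi$ is regular on $\Sigma$. It tends to $0$ at infinity, so it vanishes. Hence $b=0$, and Theorem~\ref{thm:cubic} is proved.

\section{Proof of Theorem~\ref{thm:miura}}\label{sec:miura}

Let $U\subset V$ be the span of the $\one_\mu$.

\subsection{Sufficiency}

For $P={\rm Id}-zE$ we have $E_P=E$ and $P\one=\one$, so Lemma~\ref{lem:reciprocal} applies. The operator $E\Omega^\circ$ takes values in $U$. Its restriction to $U$ involves only the functions $\Omega^\circ_{\one_\mu,\one_\nu}=\delta_{\mu\nu}(w^\circ,\one_\mu)$, which do not contain $\epsilon$. So the entries of $S={\rm Id}+SE\Omega^\circ$ are polynomials in $\epsilon$.

Moreover $S\one=\sum_\mu\varphi_\mu\one_\mu$, where the $\varphi_\mu$ are invertible functions of $w^\circ$ alone. On the variables of the $\mu$-th summand we thus have $\partial^\circ_x=\varphi_\mu^{-1}\partial_x$. Hence the hierarchy \eqref{eq:reciprocal} is of finite type.

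\subsection{Necessity}

By Theorem~\ref{thm:cubic} we have $c=P.c^\circ$, with $P$ polynomial and $P\one=\one$. We linearize \eqref{eq:reciprocal} at a generic constant solution $w^\circ=u$, over an algebraic closure $\mathbb{F}$ of ${\rm Frac}\,\CC[[u]]$.

Let $\omega^\circ_a(u)$ be the joint eigenvalues of the linearized hierarchy of $c^\circ$. By Section~\ref{subsec:ADE}, they generate the functions on the spectral curve of the ADE theory at the generic point $\tau+u$. On this curve $k^\circ$ has $N$ simple poles, as we saw in the proof of Proposition~\ref{prop:line}. At a generic point the monodromy is the whole Weyl group, so the curve has one component for each summand.

The flows $\partial_b^\circ$ vanish on constant solutions. So the joint eigenvalues of the linearization of \eqref{eq:reciprocal} are $\omega^\circ_{S(u)Pa}(u)$, and the wave number is
\[
k=\omega^\circ_{\mathbf{x}}(u),\qquad\mathbf{x}=S(u)\one .
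\]
The map $S(u)P$ is invertible on $V[z]\otimes\mathbb{F}$, so the two families of eigenvalues define the same curve.

These eigenvalues are invariant under Miura transformations. By hypothesis, they are the eigenvalues of matrices that are polynomial in $k$ over $\mathbb{F}$. As in Lemma~\ref{lem:curve}, it follows that $k$ has degree $N$ and that $k^\circ$ is integral over $\mathbb{F}[k]$. So $k$ has a simple pole at each of the $N$ poles of $k^\circ$. The two functions also have the same zeros. Hence $k/k^\circ$ is constant on each component, and therefore
\[
\mathbf{x}=\sum_\mu\varphi_\mu\one_\mu,\qquad\varphi_\mu\in\CC[[u]],\quad\varphi_\mu(0)=1 .
\]

Let $\ell\in V[z]^*$ vanish on $U$, and decompose $E_P\ell=\sum_\mu a_\mu$ along the summands. Applying $\ell$ to the identity $\mathbf{x}-\one=E_P\Omega^\circ(u)\mathbf{x}$ gives
\[
\sum_\mu\varphi_\mu\,\Omega^\circ_{a_\mu,\one_\mu}(u)=0 .
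\]
Restricting $u$ to the $\mu$-th summand gives $\Omega^\circ_{a_\mu,\one_\mu}(u)=0$. But $\Omega^\circ_{vz^d,\one}(u)=(v,u^{d+1})/(d+1)!+O(u^{d+2})$, where the power is taken in the Frobenius algebra. So $a_\mu=0$.

Thus the symmetric tensor $E=E_P$ lies in $U\otimes U$. Setting $z'=0$ in the definition of $E_P$ gives $P={\rm Id}-zE$. The conditions $P(z)P(-z)^T={\rm Id}$ and $P\one=\one$ become $E^2=0$ and $E\one=0$. This proves Theorem~\ref{thm:miura}.

\section{Proof of the main theorem}\label{sec:main}

\subsection{Preliminaries}

\paragraph{Item $1$ implies all the others.}
For the DZ hierarchy this was recalled in Section~\ref{subsec:ADE}. By \eqref{eq:degree}, an irreducible ADE theory has degree at most $\delta(g+n)$ on $\oM_{g,n+1}$, since shifting only adds terms of lower degree. So \eqref{eq:integrals} vanishes unless $2g-2+n\leq g+d+\delta(g+n)$, that is, unless $g+n\leq h(d+2)/2$. This gives items $3$, $4$ and $5$ in the quantum case, hence in the classical case. Item $2$ is treated next.

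From now on it suffices to consider the classical hierarchies.

\paragraph{Items $2$ and $3$ are equivalent.}
By the dilaton equation, item $2$ says that the DR Hamiltonian $\overline g_{\one,1}$ is a polynomial in $\epsilon$. The densities satisfy the recursion \cite{BR16a}
\[
\partial_x(D-1)g_{\alpha,d+1}=\{g_{\alpha,d},\overline g_{\one,1}\},\qquad g_{\alpha,-1}=(u,e_\alpha),\qquad D=\epsilon\frac{\partial}{\partial\epsilon}+\sum u^\alpha_s\frac{\partial}{\partial u^\alpha_s}.
\]
So if $\overline g_{\one,1}$ is a polynomial in $\epsilon$, then so is every $g_{\alpha,d}$.

\paragraph{Items $4$ and $5$ each imply item $3$.}
By Pixton's formula \cite{JPPZ17}, the class $\lambda_g\DR^1_g(-1,m_1,\dots,m_n)$ is a polynomial in the $m_i$ of degree at most $2g$. Its part of degree $2g$ is $\lambda_g\DR_g(0,m_1,\dots,m_n)$. So item $4$ implies item $3$.

For the strata we use the formula conjectured in \cite{FP18} and proved in \cite{BHPSS23}. When there is a pole, it writes $\DR^1_g$ as $\oH_g$ plus a sum over star graphs. These graphs carry a meromorphic stratum at the centre and holomorphic strata at the outer vertices.

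Suppose that every order is negative or larger than $2g-2$. Then no marked point lies on an outer vertex. So the graphs and their outer factors do not depend on the orders, and the centre has genus less than $g$. By induction on $g$, the class $\lambda_g\oH_g$ is a polynomial of degree at most $2g$ on this set of orders, with the same part of degree $2g$ as $\lambda_g\DR^1_g$. The set is Zariski dense in $\{\sum m_i=2g-1\}$. So item $5$ implies item $3$.

\medskip

It remains to deduce item $1$ from item $6$, and from item $2$. In both cases Theorem~\ref{thm:miura} gives $c=P.c^\circ$ with $P={\rm Id}-zE$, and we must show that $E=0$.

\subsection{The DZ hierarchy}\label{subsec:DZ}

In DZ coordinates the eigenvector $\phi=k\,y_1$ is already rational. If the DZ hierarchy is of finite type, then \eqref{eq:recursion} shows that $(\phi_{12},v)=k_{12}\,\omega_{12,v}(A-1)$ is rational. So $A$ is rational, and so is $A^\circ$ for the same reason.

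We have $E_R=E_{R^\circ}+R^\circ(z)ER^\circ(z')^T$. For $p$ in the $\mu$-th summand and $q$ in the $\nu$-th one, this gives
\[
A(p,q)=A^\circ(p,q)\,\exp\left(E_{\mu\nu}\,k(p)k(q)\right).
\]
The exponential is algebraic only if $E_{\mu\nu}=0$.

\subsection{The DR hierarchy}\label{subsec:DR}

For $a,b\in V[z]$, consider the series
\[
Q_{a,b}(t,k)=\sum_{g,n}\frac{k^{2g}}{n!}\int_{\DR_g(1,-1,0,\dots,0)}\lambda_g\,c_{g,n+2}\left(a\otimes b\otimes t^{\otimes n}\right),
\]
where $z$ is replaced at each point by the psi-class. By item $2$, it is a polynomial in $k$ when $a$, $b$ and $t=u$ lie in $V$.

We compute $Q$ from the graph sum for $P.c^\circ$. Because of $\lambda_g$, only trees contribute, and $\lambda_g\DR_g$ splits as a product over the vertices. A vertex of genus $g'$ off the path between the first two legs carries $\lambda_{g'}\DR_{g'}(0,\dots,0)=\pm\lambda_{g'}^2$. So it has genus $0$. Summing over the paths and the attached trees gives
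\[
Q=P^TQ^\circ({\rm Id}-EQ^\circ)^{-1}P,\qquad Q^\circ=Q^\circ(\tilde t,k),\qquad\tilde t=Pu+E\,dF^\circ_0(\tilde t).
\]

Let $\tilde u$ be the constant term of $\tilde t$ in $z$. The change of variables $u\mapsto\tilde u$ is invertible, and $Eu=E\tilde u$ since $E^2=0$. Put $x_\mu=(\tilde u,\one_\mu)$ and $\varphi_\mu=1+\sum_\nu E_{\mu\nu}x_\nu$. Then
\[
\tilde t=\tilde u+z\sum_\mu(1-\varphi_\mu)\one_\mu .
\]
We remove the insertions of $z\one_\mu$ by the dilaton equation. By \eqref{eq:degree}, the only remaining term of $Q^\circ_{\one_\mu,\one_\mu}$ of positive genus has $g=1$ and $n=0$. Since $\int_{\DR_1(1,-1)}\lambda_1=\frac1{24}$, we find
\[
Q^\circ_{\one_\mu,\one_\mu}=\frac{x_\mu}{\varphi_\mu}+\frac{N_\mu k^2}{24\,\varphi_\mu^2}.
\]

Let $\mathsf{D}$ be the diagonal matrix with these entries, and let $\mathsf{E}=(E_{\mu\nu})$. Since $PE=E$, the tensor $E+EQE$ has matrix $\mathsf{C}=({\rm Id}-\mathsf{E}\mathsf{D})^{-1}\mathsf{E}$. So $\mathsf{C}$ is a polynomial in $k$, and so is $({\rm Id}-\mathsf{E}\mathsf{D})^{-1}={\rm Id}+\mathsf{C}\mathsf{D}$. Hence $\det({\rm Id}-\mathsf{E}\mathsf{D})$ does not depend on $k$. Its logarithmic derivative with respect to $k^2$ at $k=0$ gives
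\[
\sum_\mu\frac{N_\mu}{\varphi_\mu^2}\,\mathsf{C}_{\mu\mu}\big|_{k=0}=0 .
\]

Fix $\nu$, and set $x_\mu=0$ for $\mu\neq\nu$. Then $\mathsf{C}_{\mu\mu}|_{k=0}=E_{\mu\mu}+E_{\mu\nu}^2x_\nu$, and the identity becomes
\[
\sum_\mu N_\mu\,\frac{E_{\mu\mu}+E_{\mu\nu}^2x_\nu}{(1+E_{\mu\nu}x_\nu)^2}=0 .
\]
Expand this rational function at $x_\nu=\infty$. The coefficient of $1/x_\nu$ is the sum of the $N_\mu$ over those $\mu$ with $E_{\mu\nu}\neq0$. The ranks $N_\mu$ are positive, so there is no such $\mu$. Hence $E=0$, and the main theorem is proved.

\end{document}
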